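\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Ls}{\mathbb{L}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\df}{\stackrel{{\rm def}}{=}}
\newcommand{\av}[1]{\big\langle #1\big\rangle_T}
\allowdisplaybreaks

\begin{document}

\title[The zeroth law for 3D NSEs with transport noise]{On the zeroth law and the inertial range of the forced 3D Navier-Stokes equations with transport noise}
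\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the zeroth law of turbulence for the 3D Navier-Stokes equations with an arbitrary non-zero steady force and a Kraichnan transport noise of small H\"older exponent $\alpha$. The noise does not depend on the viscosity $\nu$ and may be arbitrarily weak. For every Leray solution, the long-time averages of the energy and of the viscous dissipation lie between positive constants independent of $\nu$. The second-order structure function, truncated on rare events, is comparable to $r^2/(\nu+r^{2\alpha})$ at every scale $r$. For all data of finite energy, Leray solutions obey a Sobolev bound that is uniform in $\nu$, and subsequences converge in law, in the strong topology, to dissipative weak solutions of the stochastic Euler equations. The problem is supercritical, and no smallness or regularity of solutions is assumed. The main tools are a logarithmic renormalization of the energy flux and a duality argument.
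\end{abstract}

\maketitle

\section{Introduction and statement of the main results}
This paper concerns the statistics, at high Reynolds numbers, of the forced 3D Navier-Stokes equations (NSEs) with transport noise:
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
\partial_t u^\nu+(u^\nu\cdot\nabla)u^\nu&=-\nabla p^\nu+\nu\Delta u^\nu+f\\
&\quad+\sqrt{\mu}\sum_{k,j}\big[-\nabla\widetilde p^{\,\nu}_{k,j}+\theta_k(\sigma_{k,j}\cdot\nabla)u^\nu\big]\circ\dot W^{k,j}_t,\\
\nabla\cdot u^\nu&=0,\qquad u^\nu(0,\cdot)=u_0,
\end{aligned}
\right.
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. The force $f$ is deterministic and independent of time, and $\mu>0$ is the intensity of the noise. The indices run over $k\in\Z^3_0=\Z^3\setminus\{0\}$ and $j\in\{1,2\}$. The $W^{k,j}$ are independent Brownian motions and the $\sigma_{k,j}$ are the divergence-free Fourier modes of Subsection \ref{ss:noise}. The coefficients are those of Kraichnan's model \cite{K68} with H\"older exponent $\alpha$:
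\begin{equation}\label{eq:theta}
\theta_k=c_\alpha|k|^{-3/2-\alpha},\qquad\text{with $c_\alpha>0$ such that }\|\theta\|_{\ell^2}=1.
\end{equation}
Neither the force nor the noise depends on the viscosity $\nu$.

Kolmogorov's theory \cite{Frisch} makes two basic predictions about a steadily forced fluid as $\nu\downarrow0$. The first is the \emph{zeroth law}: the mean energy stays bounded, and the mean dissipation rate $\nu\|\nabla u^\nu\|_{L^2}^2$ stays away from zero. The second is the existence of an \emph{inertial range} of scales in which velocity increments follow a power law.

For the deterministic NSEs, anomalous dissipation has been obtained for specially built forces and solutions, see e.g.\ \cite{BDL,BCCDLS}. Results on general Leray solutions are conditional. For instance, a uniform power-law bound on increments is the hypothesis under which the inviscid limit is known to solve the Euler equations \cite{CG,CV,DN}. Similarly, a weak form of the energy bound is the hypothesis under which the $4/5$ law is derived in \cite{BCPW}.

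Transport noise models advection by unresolved eddies \cite{FL,MR}. It is a natural setting for these questions because it neither injects nor removes energy. Smooth solutions of \eqref{eq:NS} satisfy, path by path,
\[
\|u^\nu(t)\|_{L^2}^2+2\nu\int_0^t\|\nabla u^\nu\|_{L^2}^2\,\dd s=\|u_0\|_{L^2}^2+2\int_0^t(f,u^\nu)\,\dd s,
\]
exactly as when $\mu=0$. Agresti \cite{A24} showed that arbitrarily weak transport noise produces anomalous dissipation for the unforced 2D NSEs on a finite time interval, provided the noise is moved to higher frequencies as $\nu\downarrow0$. His three-dimensional statement \cite[Remark 5.2]{A24} is conditional on well-posedness and a priori bounds in a subcritical space.

Here we establish the zeroth law and an inertial range for \eqref{eq:NS} when $\alpha$ is small. The results hold for every intensity, every non-zero force and every Leray solution, whether or not it is smooth or unique.

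\subsection{Main results}
Let $\Ls^2$ and $\Hs^s$ be the spaces of mean-zero, divergence-free vector fields in $L^2(\T^3;\R^3)$ and $H^s(\T^3;\R^3)$. We define the ensemble average of a process $X$ and the second-order structure function of a field $v$ by
\[
\av{X}\df\frac1T\,\E\int_0^TX(t)\,\dd t,\qquad
S_r(v)\df\frac1{|B_r|}\int_{B_r}\|v(\cdot+h)-v\|_{L^2}^2\,\dd h,
\]
where $B_r=\{h\in\R^3:|h|\le r\}$. Leray solutions are introduced in Definition \ref{def:sol}. They exist for all $u_0,f\in\Ls^2$. Throughout, $\alpha_0\in(0,\frac1{100}]$ is an \emph{absolute} constant, fixed in the course of the proofs.

\begin{theorem}[Zeroth law and inertial range -- Forced 3D NSEs]\label{t:main}
Let $\alpha\in(0,\alpha_0]$, $\mu>0$ and $f\in\Ls^2\setminus\{0\}$. There are $c,C>0$, depending only on $(\alpha,\mu,f)$, with the following property. For all $\nu\in(0,1]$, all $u_0\in\Ls^2$, every Leray solution $u^\nu$ to \eqref{eq:NS} and all $T\ge C(1+\|u_0\|_{L^2})^6$,
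\begin{equation}\label{eq:zeroth}
c\le\av{\|u^\nu\|_{L^2}^2}\le C,\qquad c\le\av{\nu\|\nabla u^\nu\|_{L^2}^2}\le C,
\end{equation}
and
\begin{equation}\label{eq:spectrum}
\frac{c\,r^2}{\nu+r^{2\alpha}}\le\av{S_r(u^\nu)\wedge r^{3/2}}\le\frac{C\,r^2}{\nu+r^{2\alpha}}\qquad\text{for all }r\in(0,1].
\end{equation}
Moreover, $\av{\|u^\nu\|_{H^s}^2}\le C(\alpha,\mu,f,s)$ for all $s<1-6\alpha$.
\end{theorem}

Thus the dissipation scale is $\nu^{1/(2\alpha)}$. Above it the structure function scales like $r^{2-2\alpha}$, and below it like $r^2/\nu$. The averaging time does not depend on $\nu$, so the limits $T\to\infty$ and $\nu\downarrow0$ may be taken in any order.

The truncation level $r^{3/2}$ is far above $r^{2-2\alpha}$ and is rarely reached. Indeed, the last assertion gives $\av{S_r(u^\nu)}\le Cr^{15/8}$, so the truncation is active on a fraction at most $Cr^{3/8}$ of times and realizations. It can of course be dropped in the lower bound. In the upper bound it can be dropped for the moment of order $\frac12$: since $S_r^{1/2}\le(S_r\wedge r^{3/2})^{1/2}+r^{-3/4}S_r$, we have $\av{S_r(u^\nu)^{1/2}}\le Cr^{1-\alpha}$.

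The next result is the counterpart of Theorem \ref{t:main} on an arbitrary time interval.

\begin{theorem}[Anomalous regularization -- Arbitrary data of finite energy]\label{t:reg}
Let $\alpha\in(0,\alpha_0]$, $\mu,T>0$, $s<1-6\alpha$ and $u_0,f\in\Ls^2$. For all $\nu\in(0,1]$, every Leray solution to \eqref{eq:NS} satisfies
\begin{equation}\label{eq:reg}
\E\int_0^T\|u^\nu\|_{H^s}^2\,\dd t\le C(\alpha,\mu,s)\,\big(1+\|u_0\|_{L^2}+T\|f\|_{L^2}\big)^{17/8}.
\end{equation}
If $(u_0,f)\ne(0,0)$, then also
\begin{equation}\label{eq:AD}
\E\int_0^T\nu\|\nabla u^\nu\|_{L^2}^2\,\dd t\ge c(\alpha,\mu,T,u_0,f)>0.
\end{equation}
\end{theorem}

The bound \eqref{eq:reg} is an estimate of the type assumed in \cite{CG,CV,DN}. It excludes oscillations and concentrations in the inviscid limit. By the stochastic Euler equations we mean \eqref{eq:NS} with $\nu=0$.

\begin{theorem}[Inviscid limit -- Dissipative Euler flows]\label{t:euler}
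Let $\alpha\in(0,\alpha_0]$, $\mu>0$ and $u_0,f\in\Ls^2$.
\begin{enumerate}
\item[{\rm(1)}] Every sequence of Leray solutions to \eqref{eq:NS} with $\nu\downarrow0$ has a subsequence that converges in law in $L^2_{\rm loc}([0,\infty);\Hs^s)$, for all $s<1-6\alpha$, to a global weak solution $u$ of the stochastic Euler equations. If $(u_0,f)\neq(0,0)$, then
\[
\E\|u(t)\|_{L^2}^2<\|u_0\|_{L^2}^2+2\,\E\int_0^t(f,u)\,\dd t'\qquad\text{for all }t>0.
\]
\item[{\rm(2)}] If $f\ne0$, the stochastic Euler equations have a statistically stationary weak solution $u$, which is a limit in law of time-shifted Leray solutions, such that
\[
\E(f,u)>0,\qquad cr^{2-2\alpha}\le\E\big[S_r(u)\wedge r^{3/2}\big]\le Cr^{2-2\alpha}\ \text{ for all }r\in(0,1],
\]
and $\E\|u\|_{H^s}^2<\infty$ for all $s<1-6\alpha$.
\end{enumerate}
\end{theorem}

\subsection{Heuristics for the inertial range}\label{ss:heuristics}
This subsection is not used in the proofs. The modes of the noise above a frequency $M$ act on lower frequencies as an eddy viscosity of size $\mu M^{-2\alpha}$. Put $Z=S_{1/M}(u^\nu)$. Noise and viscosity together then remove energy from the frequencies below $M$ at the rate $(\nu+\mu M^{-2\alpha})M^2Z$. If this rate is of order one for all $M$, one arrives at \eqref{eq:spectrum}.

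The difficulty is the convective flux. It has no sign and can be as large as $M^{5/2}Z^{3/2}$. It is dominated by the flux of the noise only if $Z\ll M^{-1-4\alpha}$, whereas a bound on the energy gives only $Z\lesssim1$. So the problem is supercritical however small $\alpha$ is. A priori, convection could send back to large scales all the energy that the noise removes from them.

\subsection{Strategy, novelty, physical interpretation and comparison}
\subsubsection{Strategy}
For the upper bounds we apply It\^o's formula to $z\log(1+Z/z)$ with $z=M^{-3/2}$. This multiplies every flux by $(1+Z/z)^{-1}$, which switches off the dangerous regime. The price is an It\^o correction with the wrong sign. A commutator identity shows that it is at most $O(\alpha)$ times the flux of the noise, so it can be absorbed.

We thereby control the flux at those times when $Z\le z$. The remaining times are rare, to an extent measured by the very Sobolev norm we are estimating. Estimating the frequency $K$ through the flux at the much higher frequency $M\eqsim K^6$ then closes the estimate for data of any size.

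For the lower bounds we build from $u^\nu$ a solution $v$ of the linear stochastic Stokes system. It follows the part of the cascade that is fed by one shell of the noise. We show that the small scales of $u^\nu$ stay correlated with those of $v$. Hence they cannot be much smaller than those of $v$.

\subsubsection{Novelty -- Flux estimates in a supercritical regime}
The eddy viscosity of transport noise was identified in \cite{G20,FL}. The coercivity of Kraichnan noise in negative Sobolev norms is due to Coghi and Maurelli \cite{CM}, and was developed for linear models in \cite{GGM,BGM,DGP,R25}. Lemma \ref{l:coercive} is a version of it for divergence-free fields.

The new steps are the renormalized flux inequality (Proposition \ref{p:flux}), its use across widely separated scales (Proposition \ref{p:sobolev}), and the duality argument (Proposition \ref{p:lower}). The last one bounds the \emph{viscous} dissipation from below, although Leray solutions are not known to satisfy the energy equality.

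Some of the devices are classical. Concave functions of norms of Leray solutions were used in \cite{FGT}. The use of $v$ is in the spirit of Tartar's oscillating test functions. The lower bound on the energy follows \cite{DF}. Treating the exponent of the noise as a small parameter goes back to \cite{GK}.

\subsubsection{Physical interpretation and limitations}
The law \eqref{eq:spectrum} corresponds to an energy spectrum $|k|^{-3+2\alpha}$. As in \cite{A24}, the cascade that we detect is driven by the noise, and our results say that convection cannot undo it. Kolmogorov's exponent $-5/3$ would correspond to $\alpha=2/3$, which is outside our range. We have not computed $\alpha_0$. The constants are not uniform as $\mu\downarrow0$, so nothing is claimed about the deterministic NSEs. We do not know whether the truncation in the upper bound of \eqref{eq:spectrum} can be removed.

\subsubsection{Further comparison with the literature}
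In \cite{HPZZ}, total dissipation for the 3D NSEs is produced by a transport noise whose intensity blows up at a prescribed time. In \cite{A26}, smoothness with high probability is proved at fixed viscosity, for a noise chosen according to the size of the data in a subcritical space.

For a fixed Kraichnan noise, anomalous dissipation and regularization are known for passive scalars \cite{R24,GGM,DGP,R25} and for 2D active scalars \cite{GLP,LT}. The work \cite{GLP} reaches some supercritical regimes by using $L^p$-bounds with $p>2$ on the transported scalar. No such bounds are available for the velocity in \eqref{eq:NS}.

Inviscid limits of the 3D NSEs with transport noise were identified in \cite{GL} in a generalized class of solutions that allows for defects. Weak solutions of the Euler equations with transport noise were built by convex integration in \cite{HLP}. Finally, two-sided bounds such as \eqref{eq:zeroth}--\eqref{eq:spectrum} are known for the one-dimensional stochastic Burgers equation \cite{BK}.

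\section{Preliminaries}
\subsection{Notation}
The torus carries the normalized Lebesgue measure, and $(\cdot,\cdot)$ is the inner product of $L^2$. We write
\[
\|v\|_s^2\df\sum_{l\in\Z_0^3}|l|^{2s}|\widehat v(l)|^2,\qquad\|v\|\df\|v\|_0,\qquad s_0\df\tfrac{15}{16}.
\]
Note that $s_0<1-6\alpha$. The Helmholtz projection is $\mathbb P$, the orthogonal projection onto $l^\perp$ is $P_l$, and $P_0=0$. Fourier multipliers are identified with their symbols.

The symbols $\lesssim$, $\gtrsim$ and $\eqsim$ hide \emph{absolute} constants. In particular, these are independent of $\alpha$. The constants $c,C$ may depend on $\alpha$, $\mu$, $f$ and on other indicated parameters, but never on $\nu\in(0,1]$. We usually write $u$ for $u^\nu$.

\subsection{Structure of the noise}\label{ss:noise}
Split $\Z_0^3$ into two sets $\Z^3_+$ and $\Z^3_-=-\Z^3_+$. Let $(a_{k,1},a_{k,2})$ be an orthonormal basis of $k^\perp$ with $a_{-k,j}=a_{k,j}$. Put $\sigma_{k,j}=\sqrt2\,a_{k,j}\cos(k\cdot x)$ for $k\in\Z_+^3$, and $\sigma_{k,j}=\sqrt2\,a_{k,j}\sin(k\cdot x)$ for $k\in\Z_-^3$. We abbreviate $n=(k,j)$ and set
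\[
L_nv\df\sqrt\mu\,\theta_k\,\mathbb P[(\sigma_n\cdot\nabla)v],\qquad(Av,w)\df\frac12\sum_n(L_nv,L_nw).
\]
Each $L_n$ is skew-symmetric on $\Ls^2$, and $-A=\frac12\sum_nL_n^2$ is the It\^o--Stratonovich corrector.

Let $\mathcal K=-\mathcal K\subseteq\Z_0^3$, let $\varphi$ be a bounded, real, even symbol, and let $v,w\in\Hs^1$. Replacing each pair $(\sqrt2\cos(k\cdot x),\sqrt2\sin(k\cdot x))$ by $(e^{ik\cdot x},e^{-ik\cdot x})$ is a unitary change of basis. Hence
\begin{equation}\label{eq:fourier}
\sum_{n:\,k\in\mathcal K}(\varphi L_nv,L_nw)=\mu\sum_{l}\sum_{k\in\mathcal K}\theta_k^2\,|P_kl|^2\,\varphi(l+k)\,P_{l+k}\widehat v(l)\cdot\overline{\widehat w(l)}.
\end{equation}
In particular, $A$ is a matrix-valued Fourier multiplier and $0\le A\le-\frac\mu2\Delta$.

Since $\sum_k|k|^{-3-2\alpha}\eqsim\alpha^{-1}$, we have, for all $\rho\ge1$,
\begin{equation}\label{eq:sums}
\theta_k^2\eqsim\alpha|k|^{-3-2\alpha},\qquad\sum_{|k|>\rho}\theta_k^2\lesssim\rho^{-2\alpha},\qquad\sum_{|k|\le\rho}\theta_k^2|k|\lesssim\alpha\rho^{1-2\alpha}.
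\end{equation}
The last sum carries a factor $\alpha$, while the tail does not. This is the source of smallness in all that follows.

\begin{lemma}[Eddy viscosity]\label{l:eddy}
There is an absolute constant $\rho_0\geq1$ such that, for all $l\in\Z_0^3$ and $\eta\in\mathbb C^3$ with $\eta\cdot l=0$,
\begin{align}
\label{eq:shell}
\sum_{\rho<|k|\le2\rho}\theta_k^2|P_kl|^2|P_{l+k}\eta|^2&\gtrsim\alpha\rho^{-2\alpha}|l|^2|\eta|^2&&\text{for }\rho\ge\rho_0,\\
\label{eq:tail}
\sum_{|k|>\rho}\theta_k^2|P_kl|^2|P_{l+k}\eta|^2&\eqsim\rho^{-2\alpha}|l|^2|\eta|^2&&\text{for }\rho\ge1.
\end{align}
\end{lemma}

\begin{proof}
By separating real and imaginary parts, we may assume $\eta\in\R^3$. Let $e$ be a unit vector orthogonal to $l$ and $\eta$, and consider $k$ in the cone $k\cdot e\ge\frac9{10}|k|$. The component of $k$ orthogonal to $e$ has length at most $\frac9{20}|k|$. Hence $|P_kl|^2\ge\frac34|l|^2$ and $|\eta\cdot(l+k)|\le\frac9{20}|k||\eta|$. As $|l+k|\ge(l+k)\cdot e\ge\frac9{10}|k|$, we also get $|P_{l+k}\eta|^2\ge\frac34|\eta|^2$.

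For $\rho\ge\rho_0$, the cone contains $\gtrsim\rho^3$ lattice points with $\rho<|k|\le2\rho$. This gives \eqref{eq:shell}. Summing over dyadic shells and using $\alpha\sum_{i\ge0}2^{-2\alpha i}\eqsim1$ gives the lower bound in \eqref{eq:tail}. The upper bound follows from \eqref{eq:sums}.
\end{proof}

\subsection{Solution concept and existence}
\begin{definition}[Leray solutions]\label{def:sol}
Let $\nu>0$ and $u_0,f\in\Ls^2$. A \emph{Leray solution} to \eqref{eq:NS} consists of a probability space with a complete right-continuous filtration $(\F_t)_{t\ge0}$, independent standard $(\F_t)$-Brownian motions $(W^n)_n$, and an adapted process $u$, such that the following hold a.s.
\begin{itemize}
\item $u$ is weakly continuous in $\Ls^2$ and belongs to $L^2_{\rm loc}([0,\infty);\Hs^1)$.
\item For all smooth $\zeta\in\Ls^2$ and all $t\ge0$,
\begin{equation}\label{eq:weak}
\begin{aligned}
(u(t)-u_0,\zeta)={}&\int_0^t\big[(u,\nu\Delta\zeta-A\zeta+(u\cdot\nabla)\zeta)+(f,\zeta)\big]\,\dd s\\
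&-\sum_n\int_0^t(u,L_n\zeta)\,\dd W^n.
\end{aligned}
\end{equation}
\item For $t_0=0$ and a.e.\ $t_0>0$, and for all $t\ge t_0$,
\begin{equation}\label{eq:energy}
\|u(t)\|^2+2\nu\int_{t_0}^t\|\nabla u\|^2\,\dd s\le\|u(t_0)\|^2+2\int_{t_0}^t(f,u)\,\dd s.
\end{equation}
\end{itemize}
A \emph{weak solution of the stochastic Euler equations} is an adapted, weakly continuous, $\Ls^2$-valued process that satisfies \eqref{eq:weak} with $\nu=0$ and a possibly random $u_0$.
\end{definition}

Leray solutions are obtained by the compactness method of \cite{FG}, see also \cite{MR}. Apply a Fourier--Galerkin projection $\pi_m$ to the It\^o equation \eqref{eq:weak}. Since $(v,L_nv)=0$ and $\sum_n\|\pi_mL_nv\|^2\le2(Av,v)$, the approximations satisfy \eqref{eq:energy} pathwise. After a change of probability space, a subsequence converges a.s.\ in $L^2_{\rm loc}([0,\infty);\Ls^2)\cap C([0,\infty);\Hs^{-1})$. This convergence preserves \eqref{eq:energy} in the stated form.

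It is convenient to turn \eqref{eq:energy} into an equality. The function
\[
G(t)=\|u_0\|^2+2\int_0^t(f,u)\,\dd s-\|u(t)\|^2
\]
is non-negative, upper semicontinuous, and non-decreasing on a set of full measure. Define the \emph{total dissipation} and the energy by
\[
\D_t\df\lim_{h\downarrow0}\frac1h\int_t^{t+h}G\,\dd s,\qquad\En_t\df\|u_0\|^2+2\int_0^t(f,u)\,\dd s-\D_t .
\]
Then $\D$ is adapted, right-continuous and non-decreasing, with $\D_0=0$ and $\D_t\ge2\nu\int_0^t\|\nabla u\|^2\,\dd s$. Also, $\En_t\ge\|u(t)\|^2$ for all $t$, with equality for a.e.\ $t$. Since $\En_t\le\En_{t_0}+2\|f\|\int_{t_0}^t\En_s^{1/2}\,\dd s$, we have
\begin{equation}\label{eq:growth}
\En_t^{1/2}\le\En_{t_0}^{1/2}+(t-t_0)\|f\|\qquad\text{for all }t\ge t_0\ge0.
\end{equation}
So, for fixed $\nu$ and on bounded time intervals, $\En$, $\D$ and $\int_0^\cdot\|\nabla u\|^2\,\dd s$ are bounded by deterministic constants. We write $\E_t=\E[\,\cdot\,|\F_t]$.

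\section{Upper bounds -- The renormalized energy flux}
\subsection{The flux through a fixed scale}
For real $M\ge1$ and $v,w\in\Hs^1$, set
\begin{gather*}
\varphi_M(l)\df\frac{M^2}{M^2+|l|^2},\qquad Z_M(v)\df(v-\varphi_Mv,v),\qquad\lambda_M\df\nu M^2+M^{2-2\alpha},\\
\Pi_M(v,w)\df2\nu(\varphi_M\nabla v,\nabla w)+2(A\varphi_Mv,w)-\sum_n(\varphi_ML_nv,L_nw),
\end{gather*}
and $\Pi_M(v)\df\Pi_M(v,v)$. The small-scale energy $Z_M$ is non-increasing in $M$. By Plancherel's identity,
\begin{equation}\label{eq:Z}
Z_M(v)\eqsim\sum_l\Big(1\wedge\frac{|l|}M\Big)^2|\widehat v(l)|^2\eqsim S_{1/M}(v),\qquad Z_M(v)\le M^{-2s}\|v\|_s^2
\end{equation}
for $s\in[0,1]$.

Let $u$ be a Leray solution. Since $\|(u\cdot\nabla)u\|_{-1}\lesssim\|\nabla u\|^2$ and $\varphi_M^{1/2}$ gains one derivative, $\varphi_M^{1/2}u$ is an It\^o process in $\Ls^2$. Therefore
\begin{equation}\label{eq:low}
\dd(\varphi_Mu,u)=\big[-\Pi_M(u)+2(\varphi_Mu,f-(u\cdot\nabla)u)\big]\,\dd t+2\sum_n(\varphi_Mu,L_nu)\,\dd W^n.
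\end{equation}
The next two lemmas estimate the terms of this balance.

\begin{lemma}[Coercivity of the flux]\label{l:coercive}
If $\alpha_0$ is small enough, then for all $M\ge1$ and $v\in\Hs^1$,
\begin{equation}\label{eq:coercive}
\Pi_M(v)\eqsim\sum_l\big(\nu+\mu(M\vee|l|)^{-2\alpha}\big)(M\wedge|l|)^2|\widehat v(l)|^2.
\end{equation}
In particular, $\Pi_M$ is a non-negative symmetric form, and
\begin{equation}\label{eq:coercive2}
c\,\lambda_M\sum_{|l|\le M}\frac{|l|^2}{M^2}|\widehat v(l)|^2\le\Pi_M(v)\le C\lambda_MZ_M(v).
\end{equation}
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_M$. By \eqref{eq:fourier}, the mode $l$ contributes to $\Pi_M(v)$ the amount
\[
2\nu|l|^2\varphi(l)|\widehat v(l)|^2+\mu\sum_k\theta_k^2|P_kl|^2\big(\varphi(l)-\varphi(l+k)\big)|P_{l+k}\widehat v(l)|^2.
\]
Let $m=M\vee|l|$. Then $\frac12M^2m^{-2}\le\varphi(l)\le M^2m^{-2}$, so $|l|^2\varphi(l)\eqsim(M\wedge|l|)^2$. If $|k|>4m$, then $\varphi(l+k)\le\frac29\varphi(l)$. By \eqref{eq:tail}, these $k$ contribute $\eqsim\mu m^{-2\alpha}|l|^2\varphi(l)|\widehat v(l)|^2$. It thus suffices to show that
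\begin{equation}\label{eq:near}
\sum_{|k|\le4m}\theta_k^2\,|\varphi(l)-\varphi(l+k)|\lesssim\alpha\,m^{-2\alpha}\varphi(l).
\end{equation}
If $|k|\le m/2$, then $M^2+|l+tk|^2\ge m^2/4$ for $t\in[0,1]$. Hence $|\varphi(l)-\varphi(l+k)|\lesssim\varphi(l)|k|/m$, and we apply \eqref{eq:sums}. If $m/2<|k|\le4m$, then $\theta_k^2\lesssim\alpha m^{-3-2\alpha}$, and we use $\sum_{|l'|\le5m}\varphi(l')\lesssim M^2m\lesssim m^3\varphi(l)$. This proves \eqref{eq:near}.
\end{proof}

\begin{lemma}[Fluctuations and convective flux]\label{l:errors}
For all $M\ge1$ and $v\in\Hs^1$,
\begin{align}
\label{eq:QV}
\Gamma_M(v)\df\sum_n(\varphi_Mv,L_nv)^2&\lesssim\alpha\,Z_M(v)\,\Pi_M(v),\\
\label{eq:NL}
|(\varphi_Mv,(v\cdot\nabla)v)|&\lesssim M^{5/8}Z_M(v)^{1/2}\|v\|_{s_0}^2.
\end{align}
\end{lemma}

\begin{proof}
Put $\bar v=\varphi_Mv$, $v'=v-\bar v=-M^{-2}\Delta\bar v$ and $\tau_{ij}=\partial_i\bar v\cdot\partial_j\bar v$. Comparing symbols, and using \eqref{eq:coercive} for the second bound, we find
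\begin{equation}\label{eq:symbols}
\|\bar v\|_a^2\le M^{2a}Z_M(v)\ \text{ for }a\in[1,2],\qquad\mu\|\bar v\|_{2-\alpha}^2\lesssim M^2\,\Pi_M(v).
\end{equation}
For a divergence-free field $b\in H^1$, two integrations by parts give
\begin{equation}\label{eq:commutator}
(\bar v,(b\cdot\nabla)v)=-((b\cdot\nabla)\bar v,v')=-M^{-2}\sum_{i,j}(\partial_jb_i,\tau_{ij}).
\end{equation}

We first take $b=\sqrt\mu\,\theta_k\sigma_n$ and sum the squares. We use the Sobolev embeddings $L^{3/(2+\alpha)}\hookrightarrow H^{-1/2-\alpha}$ and $H^{(1-\alpha)/2}\hookrightarrow L^{6/(2+\alpha)}$, whose constants are uniform in $\alpha\le\frac1{100}$. This yields
\begin{align*}
\Gamma_M(v)&\lesssim\frac{\mu}{M^{4}}\sum_k\theta_k^2|k|^2|\widehat\tau(k)|^2\lesssim\frac{\alpha\mu}{M^{4}}\|\tau\|_{-1/2-\alpha}^2\lesssim\frac{\alpha\mu}{M^{4}}\|\nabla\bar v\|_{L^{6/(2+\alpha)}}^4\\
&\lesssim\frac{\alpha\mu}{M^{4}}\|\bar v\|_{(3-\alpha)/2}^4\le\frac{\alpha\mu}{M^{4}}\|\bar v\|_1^2\|\bar v\|_{2-\alpha}^2.
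\end{align*}
Now \eqref{eq:QV} follows from \eqref{eq:symbols}.

Next, we use \eqref{eq:commutator} with $b=\bar v$ and with $b=v'$:
\begin{align*}
|(\bar v,(v\cdot\nabla)v)|&\lesssim M^{-2}\|\nabla\bar v\|_{L^3}^3+\|\nabla\bar v\|_{L^6}\|v'\|_{L^2}\|v'\|_{L^3}\\
&\lesssim M^{-2}\|\bar v\|_{3/2}^3+\|\bar v\|_2\|v'\|\|v'\|_{1/2}.
\end{align*}
We have $\|v'\|_a\le M^{a-s_0}\|v\|_{s_0}$ for $a\in\{0,\frac12\}$. Together with \eqref{eq:symbols} and \eqref{eq:Z}, this bounds both terms by $M^{5/2-2s_0}Z_M(v)^{1/2}\|v\|_{s_0}^2$. Since $\frac52-2s_0=\frac58$, we obtain \eqref{eq:NL}.
\end{proof}

The following is the key estimate of this section.

\begin{proposition}[Renormalized flux inequality]\label{p:flux}
Let $\alpha_0$ be small enough and let $u$ be a Leray solution. Let $0\le t_0<t_1$ and $R\df\En_{t_0}^{1/2}+(t_1-t_0)\|f\|$. Then, for all $M\ge1$ and $z>0$, a.s.,
\begin{align*}
\E_{t_0}\int_{t_0}^{t_1}\frac{\Pi_M(u)}{1+Z_M(u)/z}\,\dd t\lesssim{}&\E_{t_0}[\D_{t_1}-\D_{t_0}]\\
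&+z^{1/2}\Big(R+M^{5/8}\,\E_{t_0}\int_{t_0}^{t_1}\|u\|_{s_0}^2\,\dd t\Big).
\end{align*}
\end{proposition}

\begin{proof}
Let $Z_t=\En_t-(\varphi_Mu(t),u(t))$. This is a right-continuous semimartingale with $0\le Z_t\le\En_t$ for all $t$, and $Z_t=Z_M(u(t))$ for a.e.\ $t$. By \eqref{eq:low},
\[
\dd Z=\big[\Pi_M(u)+I\big]\,\dd t-2\sum_n(\varphi_Mu,L_nu)\,\dd W^n-\dd\D,
\]
where $I=2(\varphi_Mu,(u\cdot\nabla)u)+2(f,u-\varphi_Mu)$.

Let $F(x)=z\log(1+x/z)$, so that $F'(x)=(1+x/z)^{-1}$. For $x\ge0$,
\[
0\le F(x)\le(zx)^{1/2},\quad0\le F'(x)\le1,\quad x^{1/2}F'(x)\le z^{1/2},\quad x|F''(x)|\le F'(x).
\]
We apply It\^o's formula to $F(Z)$. Because $0\le F'\le1$, the continuous part and the jumps of $\D$ together lower $F(Z)$ by at most $\D_{t_1}-\D_{t_0}$. The stochastic integral has bounded quadratic variation, so it is a martingale. Hence
\[
\E_{t_0}\int_{t_0}^{t_1}\Big[F'(Z)\big(\Pi_M(u)+I\big)+2F''(Z)\Gamma_M(u)\Big]\dd t\le\E_{t_0}\big[F(Z_{t_1})+\D_{t_1}-\D_{t_0}\big].
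\]
By \eqref{eq:QV}, we have $|F''(Z)|\Gamma_M(u)\lesssim\alpha F'(Z)\Pi_M(u)$ for a.e.\ $t$. For small $\alpha_0$, the It\^o correction is therefore absorbed by $\frac12F'(Z)\Pi_M(u)$. By \eqref{eq:NL} and $\|u-\varphi_Mu\|^2\le Z_M(u)$,
\[
F'(Z)|I|\lesssim z^{1/2}\big(M^{5/8}\|u\|_{s_0}^2+\|f\|\big).
\]
Finally, $F(Z_{t_1})\le z^{1/2}R$ by \eqref{eq:growth}.
\end{proof}

\subsection{Anomalous regularization}
We now show that the total dissipation controls a Sobolev norm, uniformly in $\nu$.

\begin{proposition}[Uniform in $\nu$-estimate]\label{p:sobolev}
Let $s\in[s_0,1-6\alpha)$. In the setting of Proposition \ref{p:flux}, there is $C=C(\alpha,\mu,s)$ such that, a.s.,
\[
\E_{t_0}\int_{t_0}^{t_1}\|u\|_s^2\,\dd t\le C(1+R)^{1/8}\,\E_{t_0}[\D_{t_1}-\D_{t_0}]+C.
\]
\end{proposition}

\begin{proof}
Denote the left-hand side by $Y$. It is finite because $\nu>0$. Put $D=\E_{t_0}[\D_{t_1}-\D_{t_0}]$. For $K\in\{1,2,4,\dots\}$, let $u_K$ be the part of $u$ with frequencies $K\le|l|<2K$. Fix an integer $\Lambda\ge2$ and set
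\[
M=\Lambda K^6,\qquad z=M^{-3/2}.
\]
By \eqref{eq:coercive2} and \eqref{eq:growth}, on $[t_0,t_1]$ we have the two bounds
\[
\|u_K\|^2\le CK^{-2}M^{2\alpha}\Pi_M(u),\qquad\|u_K\|^2\le R^2.
\]
We combine them by means of $1\le(1+x)^{-1}+x$ with $x=Z_M(u)/z$. By \eqref{eq:Z}, $x\le M^{-3/8}\|u\|_s^2$. Thus
\[
K^{2s}\|u_K\|^2\le C\Lambda^{2\alpha}K^{2s-2+12\alpha}\frac{\Pi_M(u)}{1+Z_M(u)/z}+R^2\Lambda^{-3/8}K^{-1/4}\|u\|_s^2.
\]
Both exponents of $K$ on the right are negative. We integrate in time, apply Proposition \ref{p:flux} and sum over $K$. Since $z^{1/2}M^{5/8}\le\Lambda^{-1/8}$ and $R$ is $\F_{t_0}$-measurable,
\[
Y\le C\Lambda^{2\alpha}\big(D+\Lambda^{-3/4}R\big)+C\big(\Lambda^{2\alpha-1/8}+R^2\Lambda^{-3/8}\big)Y.
\]
Almost surely, this holds for all integers $\Lambda\ge2$ at once. We take $\Lambda=\lceil C_1(1+R)^6\rceil$, with $C_1(\alpha,\mu,s)\ge2$ so large that the coefficient of $Y$ on the right is at most $\frac12$. Then $\Lambda^{2\alpha}\le C(1+R)^{1/8}$ and $\Lambda^{2\alpha-3/4}R\le1$, and the claim follows.
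\end{proof}

\subsection{Long-time averages}
The energy inequality alone bounds the mean energy of the forced system only by $O(\nu^{-2})$. Proposition \ref{p:sobolev} gives a uniform bound, because its constant grows slowly with $R$.

\begin{corollary}\label{c:upper}
Let $s\in[s_0,1-6\alpha)$ and $T\ge(1+\|u_0\|)^6$. Every Leray solution satisfies
\begin{gather}
\label{eq:averages}
\av{\En^2+\|u\|_s^2}+T^{-1}\E[\D_T+\En_T]\le C(\alpha,\mu,f,s),\\
\label{eq:upperZ}
\av{Z_M(u)\wedge M^{-3/2}}\le C(\alpha,\mu,f)\,\lambda_M^{-1}\qquad\text{for all }M\ge1.
\end{gather}
\end{corollary}

\begin{proof}
\emph{Step 1: Proof of \eqref{eq:averages}.} For integers $i\ge0$, put $V_i=1+\En_i$ and $\delta_i=\D_{i+1}-\D_i$. By \eqref{eq:growth}, there is $C_2=C_2(f)$ such that
\begin{equation}\label{eq:step}
\big|1+\En_t-V_i+\D_t-\D_i\big|\le C_2V_i^{1/2}\qquad\text{for }t\in[i,i+1].
\end{equation}
Combining this with Proposition \ref{p:sobolev} on $[i,i+1]$, where $R\le CV_i^{1/2}$, we get
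\[
V_i-C_2V_i^{1/2}-\E_i\delta_i\le1+\E_i\int_i^{i+1}\|u\|^2\,\dd t\le CV_i^{1/4}\,\E_i\delta_i+C.
\]
Hence $\E_i\delta_i\ge cV_i^{3/4}-CV_i^{1/4}$.

Let $U_i=V_i+C_2V_i^{1/2}$. By \eqref{eq:step}, $1\le V_{i+1}\le U_i-\delta_i$. Therefore
\[
V_{i+1}^3\le U_i^2(U_i-\delta_i)\le V_i^3+CV_i^{5/2}-V_i^2\delta_i,
\]
and so
\[
\E_iV_{i+1}^3\le V_i^3-cV_i^{11/4}+CV_i^{5/2}\le V_i^3-V_i^2+C.
\]
Since $V_0^3\le T$, summation gives $\sum_{0\le i<T}\E V_i^2\le CT$. Now $\delta_i\le CV_i$, and $\En\le CV_i$ on $[i,i+1]$. By Proposition \ref{p:sobolev}, also $\E_i\int_i^{i+1}\|u\|_s^2\,\dd t\le CV_i^2$. This proves \eqref{eq:averages}.

\smallskip
\emph{Step 2: Proof of \eqref{eq:upperZ}.} Let $z=M^{-3/2}$ and $M_i=2^iM$. We apply \eqref{eq:coercive2} at level $M$ to the frequencies $|l|\le M$, and at level $M_i$ to the frequencies $M_{i-1}<|l|\le M_i$. This gives $Z_M\le C\sum_{i\ge0}\lambda_{M_i}^{-1}\Pi_{M_i}$. As $Z_{M_i}\le Z_M$ and $\lambda_{M_i}\ge2^i\lambda_M$,
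\[
Z_M(u)\wedge z\le\frac{2Z_M(u)}{1+Z_M(u)/z}\le\frac C{\lambda_M}\sum_{i\ge0}2^{-i}\frac{\Pi_{M_i}(u)}{1+Z_{M_i}(u)/z}.
\]
We use Proposition \ref{p:flux} on $[0,T]$, where $R\le CT$, together with \eqref{eq:averages}. The average of the $i$-th fraction is then at most $C(1+M^{-3/4}M_i^{5/8})\le C2^{5i/8}$. Summing over $i$ proves \eqref{eq:upperZ}.
\end{proof}

\section{Lower bounds -- Duality with the linear cascade}
\subsection{Persistence of the flux at all scales}
Any solution that obeys the bounds of the previous section and has non-negligible energy must transfer energy through every scale.

\begin{proposition}[Lower bound at all scales]\label{p:lower}
Let $T>0$ and $B\ge1$. Let $u$ be a Leray solution such that
\begin{equation}\label{eq:hyp}
\av{\|u\|^4+\|u\|_{s_0}^2}+T^{-2}\,\E\|u(T)\|^2\le B,\qquad\av{\|u\|^2}\ge B^{-1}.
\end{equation}
Then there is $c=c(\alpha,\mu,f,B)>0$ such that
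\[
\av{Z_M(u)\wedge M^{-3/2}}\ge c\,\lambda_M^{-1}\ \text{ for all }M\ge1,\qquad\av{\nu\|\nabla u\|^2}\ge c.
\]
\end{proposition}

\begin{proof}
In this proof, constants may depend on $B$.

\smallskip
\emph{Step 1: The test process.} H\"older's inequality and \eqref{eq:hyp} give $\av{\|u\|}\ge B^{-2}$. Let $u_{\le K}$ be the part of $u$ with frequencies $|l|\le K$. Since $\|u-u_{\le K}\|\le K^{-s_0}\|u\|_{s_0}$, we can fix $K=K(B)\ge1$ such that
\begin{equation}\label{eq:K}
\av{\|\nabla u_{\le K}\|}\ge\tfrac12B^{-2}.
\end{equation}
Let $w=u_{\le K}/\|\nabla u_{\le K}\|$, with $w=0$ when $u_{\le K}=0$. For a number $N\ge2K\vee\rho_0$ to be chosen, let $g_n=\one_{\{N<|k|\le2N\}}L_nw$. On the same probability space as $u$, let $v$ solve
\[
\dd v=(\nu\Delta v-Av)\,\dd t+\sum_n(L_nv+g_n)\,\dd W^n,\qquad v(0)=0.
\]
By Theorem \ref{t:linear}, for all $t\ge0$ and $M\ge1$,
\begin{equation}\label{eq:v}
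\big(\E\|v(t)\|_{3/4}^{30}\big)^{1/30}\lesssim N^{-1/16},\qquad\big(\E\,Z_M(v(t))^{15}\big)^{1/15}\lesssim M^{-15/8}.
\end{equation}
The integrability of $v$ stated in that theorem also shows that the stochastic integrals below are martingales.

\smallskip
\emph{Step 2: There are $N$ and $c_1>0$, depending only on $(\alpha,\mu,f,B)$, such that}
\begin{equation}\label{eq:correlation}
\av{\Pi_M(u,v)}\ge c_1\qquad\text{for all }M\ge3N.
\end{equation}
It\^o's product rule for $(\varphi_M^{1/2}u,\varphi_M^{1/2}v)$ gives
\begin{equation}\label{eq:duality}
\begin{aligned}
\av{\Pi_M(u,v)}={}&\Big\langle\sum_n(\varphi_ML_nu,g_n)\Big\rangle_T+\av{(f-(u\cdot\nabla)u,\varphi_Mv)}\\
&-T^{-1}\,\E(u(T),\varphi_Mv(T)).
\end{aligned}
\end{equation}
We compute the first term with \eqref{eq:fourier}. Only $|l|\le K$ and $N<|k|\le2N$ occur, and for these $\varphi_M(l+k)\ge\frac12$. By \eqref{eq:shell},
\[
\sum_n(\varphi_ML_nu,g_n)\gtrsim\alpha\mu N^{-2\alpha}\|\nabla u_{\le K}\|.
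\]
For the convective term we use the product law $H^{7/8}\cdot H^{7/8}\hookrightarrow H^{1/4}$ on $\T^3$, followed by interpolation:
\[
|((u\cdot\nabla)u,\varphi_Mv)|\lesssim\|u\|_{7/8}^2\|v\|_{3/4}\le\|u\|^{2/15}\|u\|_{s_0}^{28/15}\|v\|_{3/4}.
\]
We apply H\"older's inequality with exponents $(30,\frac{15}{14},30)$, and then \eqref{eq:hyp} and \eqref{eq:v}. The average of this term is thus at most $CN^{-1/16}$, with $C$ independent of $N$ and $M$. The same bound holds for the force term and for the last term in \eqref{eq:duality}. Recalling \eqref{eq:K}, we obtain
\[
\av{\Pi_M(u,v)}\ge cN^{-2\alpha}-CN^{-1/16}.
\]
Since $2\alpha<\frac1{16}$, a large enough $N$ gives \eqref{eq:correlation}. We fix such an $N$.

\smallskip
\emph{Step 3: $\av{\Pi_M(v)}\le C$ for all $M\ge1$.} We apply It\^o's formula to $(\varphi_Mv,v)$ and discard its value at time $T$. Using \eqref{eq:fourier}, $\|\nabla w\|\le1$ and \eqref{eq:v}, we get
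\[
\av{\Pi_M(v)}\le\Big\langle\sum_n\big[2(\varphi_ML_nv,g_n)+\|g_n\|^2\big]\Big\rangle_T\le\mu\av{2K\|v\|+1}\le C.
\]

\smallskip
\emph{Step 4: Conclusion.} Let $\mathcal B=\{(t,\omega):Z_M(u)>M^{-3/2}\}$. From \eqref{eq:Z}, \eqref{eq:coercive2}, \eqref{eq:hyp}, \eqref{eq:v} and $\lambda_M\le2M^2$,
\[
\av{\one_{\mathcal B}}\le CM^{-3/8},\qquad\av{\Pi_M(u)}\le CM^{1/8},\qquad\av{\Pi_M(v)^{15}}^{1/15}\le CM^{1/8}.
\]
Since $\Pi_M$ is non-negative, $|\Pi_M(u,v)|\le\Pi_M(u)^{1/2}\Pi_M(v)^{1/2}$. H\"older's inequality with exponents $(\frac{15}7,2,30)$ then gives
\[
\av{\one_{\mathcal B}|\Pi_M(u,v)|}\le CM^{-\frac7{40}+\frac1{16}+\frac1{16}}=CM^{-1/20}.
\]
This is at most $c_1/2$ once $M\ge M_*$, for some $M_*(\alpha,\mu,f,B)\ge3N$. For such $M$, Steps 2 and 3 and \eqref{eq:coercive2} yield
\[
\frac{c_1^2}4\le\av{\one_{\mathcal B^c}\Pi_M(u)}\,\av{\Pi_M(v)}\le C\lambda_M\av{Z_M(u)\wedge M^{-3/2}}.
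\]
This is the first claim for $M\ge M_*$. It extends to $1\le M\le M_*$, because $Z_M\wedge M^{-3/2}$ is non-increasing in $M$, $\lambda_M\ge1$ and $\lambda_{M_*}\le2M_*^2$. Finally, $\lambda_MZ_M(u)\le(\nu+M^{-2\alpha})\|\nabla u\|^2$. Letting $M\to\infty$ at fixed $\nu$ proves the second claim.
\end{proof}

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:reg}}
It remains to check that the energy is not negligible. Put $x=\av{\|u\|^2}$. Taking expectations in \eqref{eq:weak} shows that, for smooth $\zeta\in\Ls^2$ and $t\le T$,
\begin{equation}\label{eq:nondegenerate}
|(u_0+tf,\zeta)|\le\|\zeta\|\,\E\|u(t)\|+C(\mu,\zeta)\,T\,(x^{1/2}+x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
Note that $\lambda_{1/r}^{-1}=r^2/(\nu+r^{2\alpha})$. All the upper bounds therefore follow from Corollary \ref{c:upper}, \eqref{eq:Z} and $\D_T\ge2\nu\int_0^T\|\nabla u\|^2\,\dd t$.

Fix a smooth $\zeta\in\Ls^2$ with $(f,\zeta)=1$. By \eqref{eq:averages}, $\|u_0\|+\E\|u(T)\|\le CT^{1/2}$. Hence \eqref{eq:nondegenerate} with $t=T$ gives
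\[
1\le CT^{-1/2}+C(x^{1/2}+x).
\]
So $x\ge c$ once $T$ also exceeds a constant depending only on $(\alpha,\mu,f)$. Thus \eqref{eq:hyp} holds with $B=B(\alpha,\mu,f)$, and Proposition \ref{p:lower} gives the remaining lower bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reg}]
We may assume $s\ge s_0$. Let $R=\|u_0\|+T\|f\|$. By \eqref{eq:growth},
\[
\D_T\le\|u_0\|^2+2\|f\|\int_0^T(\|u_0\|+t\|f\|)\,\dd t=R^2.
\]
So \eqref{eq:reg} follows from Proposition \ref{p:sobolev} on $[0,T]$. If $(u_0,f)\ne(0,0)$, choose $\zeta$ such that $t\mapsto(u_0+tf,\zeta)$ does not vanish identically. Integrating \eqref{eq:nondegenerate} over $t\in[0,T]$ gives $x\ge c(\mu,T,u_0,f)>0$. Hence \eqref{eq:hyp} holds with $B$ independent of $\nu$, and Proposition \ref{p:lower} yields \eqref{eq:AD}.
\end{proof}

\section{The inviscid limit}
\begin{proof}[Proof of Theorem \ref{t:euler}]
\emph{Step 1: Compactness.} Let $u^i$ satisfy \eqref{eq:weak} with viscosities $\nu_i\to0$ and possibly random initial data. Assume that
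\begin{equation}\label{eq:tight}
\sup_i\,\E\Big[\sup_{t\le T}\|u^i(t)\|^4+\int_0^T\|u^i\|_s^2\,\dd t\Big]<\infty\quad\text{for all }T<\infty,\ s<1-6\alpha.
\end{equation}
The drift in \eqref{eq:weak} is bounded in $\Hs^{-3}$ by $C(1+\|u^i\|^2)$, and $\sum_n\|L_nu^i\|_{-1}^2\lesssim\mu\|u^i\|^2$. By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, $(u^i)$ is bounded in $L^2(\Omega;C^{1/5}([0,T];\Hs^{-3}))$. The Arzel\`a--Ascoli theorem and interpolation with \eqref{eq:tight} show that the laws of $u^i$ are tight in
\[
\mathcal X\df C([0,\infty);\Hs^{-1})\cap\bigcap_{s<1-6\alpha}L^2_{\rm loc}([0,\infty);\Hs^s).
\]
By Skorokhod's theorem, we may assume that a subsequence converges a.s.\ in $\mathcal X$ to some $u$, jointly with the Brownian motions. Then $u^i\otimes u^i\to u\otimes u$ in $L^1_{\rm loc}([0,\infty)\times\T^3)$ a.s. Since $\sum_n\|L_n\zeta\|^2<\infty$, the integrands of the stochastic integrals in \eqref{eq:weak} converge in $L^2_{\rm loc}([0,\infty);\ell^2)$ a.s. The usual identification of the limit, as in \cite{FG}, shows that $u$ satisfies \eqref{eq:weak} with $\nu=0$. The paths of $u$ are locally bounded in $\Ls^2$ and continuous in $\Hs^{-1}$, hence weakly continuous in $\Ls^2$.

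\smallskip
\emph{Step 2: Proof of (1).} Here \eqref{eq:tight} follows from \eqref{eq:growth} and \eqref{eq:reg}. If $(u_0,f)\neq(0,0)$, then \eqref{eq:energy} and \eqref{eq:AD} give, for each $t>0$,
\[
\E\|u^{\nu_i}(t)\|^2+c(t)\le\|u_0\|^2+2\,\E\int_0^t(f,u^{\nu_i})\,\dd t',
\]
with $c(t)>0$ independent of $i$. This inequality passes to the limit by weak lower semicontinuity and Fatou's lemma.

\smallskip
\emph{Step 3: Proof of (2).} Take Leray solutions $u^{\nu_i}$ with zero initial data and $\nu_i\to0$, and let $T_i\to\infty$. Let $\tau_i$ be uniformly distributed on $[0,T_i]$ and independent of the stochastic basis of $u^{\nu_i}$. The process $u^i=u^{\nu_i}(\tau_i+\cdot)$ satisfies \eqref{eq:weak} with the shifted Brownian motions. It also satisfies \eqref{eq:tight}, by \eqref{eq:growth} and \eqref{eq:averages}. Let $u$ be a limit as in Step 1. The laws of $u^i$ and $u^i(t+\cdot)$ differ by at most $2t/T_i$ in total variation. Hence $u$ is stationary, and Fatou's lemma gives $\E\|u\|_s^2<\infty$ for $s<1-6\alpha$.

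Let $\Phi:\Ls^2\to\R$ be continuous with at most linear growth. By \eqref{eq:averages}, $\E\|u^{\nu_i}(t)\|\le C(1+t)^{1/2}$, so the ends of the averaging interval are negligible and
\[
\E\,\Phi(u(0))=\lim_{i\to\infty}\E\int_0^1\Phi(u^i)\,\dd t=\lim_{i\to\infty}\big\langle\Phi(u^{\nu_i})\big\rangle_{T_i}.
\]
For $\Phi=S_r\wedge r^{3/2}$, the two-sided bound follows from \eqref{eq:spectrum}. For $\Phi=(f,\cdot)$, \eqref{eq:energy} and \eqref{eq:zeroth} give $\langle(f,u^{\nu_i})\rangle_{T_i}\ge\langle\nu_i\|\nabla u^{\nu_i}\|^2\rangle_{T_i}\ge c$ for large $i$. Hence $\E(f,u)>0$.
\end{proof}

\appendix
\section{Moment estimates for the turbulent Stokes system}
This appendix proves the linear estimate used in Proposition \ref{p:lower}. Its role is comparable to that of the Meyers estimates in \cite{A24}, but the constants here do not depend on the viscosity.

\begin{theorem}[Uniform in $\nu$-estimates -- Turbulent Stokes system]\label{t:linear}
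Let $\alpha_0$ be small enough and let $N\ge2$. Let $w$ be a progressively measurable $\Ls^2$-valued process with frequencies in $\{|l|\le N/2\}$ and $\|\nabla w\|\le1$. Set $g_n=\one_{\{N<|k|\le2N\}}L_nw$. Then
\[
\dd v=(\nu\Delta v-Av)\,\dd t+\sum_n(L_nv+g_n)\,\dd W^n,\qquad v(0)=0,
\]
has a unique solution that belongs to $L^p(\Omega;C([0,T];\Ls^2))\cap L^2(\Omega\times(0,T);\Hs^1)$ for all $p,T<\infty$. It satisfies \eqref{eq:v} for all $t\ge0$ and $M\ge1$.
\end{theorem}

\begin{proof}
The equation is coercive, because $2(\nu\Delta v-Av,v)+\sum_n\|L_nv\|^2=-2\nu\|\nabla v\|^2$. Existence and uniqueness follow from the variational theory \cite[Theorem 4.2.4]{LR}. Since $\sum_n\|g_n\|^2\le\mu$, the drift of $\|v\|^2$ is bounded above by a constant depending on $(\nu,\mu)$. Its martingale part is $2\sum_n\int(v,g_n)\,\dd W^n$. Hence $\sup_{t\le T}\|v(t)\|$ has moments of all orders.

Fix a smooth even $\chi:\R^3\to[0,1]$, supported in $\{\frac12\le|x|\le2\}$, such that $\sum_J\chi(l/J)=1$ for $|l|\ge1$. Here $J$ runs over $\{1,2,4,\dots\}$. Let $\chi_J=\chi(\cdot/J)$. We shall prove that
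\begin{equation}\label{eq:block}
\big(\E\|\chi_Jv(t)\|^{30}\big)^{1/30}\lesssim J^{-15/16}N^{-1/16}.
\end{equation}
This implies \eqref{eq:v} by Minkowski's inequality, since
\[
\|v\|_{3/4}\lesssim\sum_JJ^{3/4}\|\chi_Jv\|,\qquad Z_M(v)^{1/2}\lesssim\sum_J\Big(1\wedge\frac JM\Big)\|\chi_Jv\|.
\]
Fix $J$, and define
\begin{gather*}
y\df\chi_Jv,\qquad r_n\df\chi_J(L_nv+g_n)-\one_{\{|k|\le J\}}L_ny,\\
Q_J^2\df\sum_l\Big(\frac{|l|}J\wedge\frac J{|l|}\Big)^2|\widehat v(l)|^2+N^{-2}\one_{\{N/4\le J\le5N\}}.
\end{gather*}
Note that $\|y\|\le2Q_J$ and $\|g_n\|\lesssim\sqrt\mu\,\theta_k$. Moreover, $\chi_Jg_n=0$ unless $N/4\le J\le5N$.

\smallskip
\emph{Step 1: It holds that}
\begin{equation}\label{eq:remainder}
\sum_n\|r_n\|^2+\sum_{n:\,|k|\le J}\|L_ny\|\|r_n\|\lesssim\alpha\mu J^{2-2\alpha}Q_J^2.
\end{equation}
Let first $|k|\le J$. The commutator $[\chi_J,L_n]$ sends the mode $l$ to the modes $l\pm k$, with coefficients of size
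\[
\lesssim\sqrt\mu\,\theta_k|l|\,|\chi_J(l\pm k)-\chi_J(l)|\lesssim\sqrt\mu\,\theta_k|k|\,\frac{|l|}J\,\one_{\{|l|\le3J\}}.
\]
Also $\|g_n\|\lesssim\sqrt\mu\,\theta_k|k|N^{-1}$. Hence $\|r_n\|\lesssim\sqrt\mu\,\theta_k|k|Q_J$, while $\|L_ny\|\lesssim\sqrt\mu\,\theta_kJQ_J$. By \eqref{eq:sums}, the terms with $|k|\le J$ satisfy the bound in \eqref{eq:remainder}.

For $|k|>J$ we use \eqref{eq:fourier}:
\[
\sum_{n:\,|k|>J}\|\chi_JL_nv\|^2\le\mu\sum_l|\widehat v(l)|^2\sum_{|k|>J,\ |l+k|\le2J}\theta_k^2|P_kl|^2.
\]
The inner sum has $\lesssim J^3$ terms. In each of them, $|k|\ge\frac13(J\vee|l|)$ and $|P_kl|=|P_k(l+k)|\le|l|\wedge2J$. The inner sum is therefore
\[
\lesssim\alpha J^{3-2\alpha}(J\vee|l|)^{-3}(J\wedge|l|)^2\le\alpha J^{2-2\alpha}\Big(\frac{|l|}J\wedge\frac J{|l|}\Big)^2.
\]
Finally, $\sum_n\|\chi_Jg_n\|^2\lesssim\alpha\mu N^{-2\alpha}\one_{\{N/4\le J\le5N\}}$. This proves \eqref{eq:remainder}.

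\smallskip
\emph{Step 2: Conclusion.} Since $(y,L_ny)=0$, It\^o's formula gives
\begin{align*}
\dd\|y\|^2={}&\Big[-2\nu\|\nabla y\|^2-\sum_{n:\,|k|>J}\|L_ny\|^2+2\sum_{n:\,|k|\le J}(L_ny,r_n)+\sum_n\|r_n\|^2\Big]\dd t\\
&+2\sum_n(y,r_n)\,\dd W^n.
\end{align*}
By \eqref{eq:fourier} and \eqref{eq:tail}, $\sum_{n:\,|k|>J}\|L_ny\|^2\gtrsim\mu J^{2-2\alpha}\|y\|^2$. We now apply It\^o's formula to $(\|y\|^2)^{15}$ and use \eqref{eq:remainder} and $\|y\|\le2Q_J$. With absolute constants $c_0,C_0>0$, we obtain
\[
\frac{\dd}{\dd t}\E\|y\|^{30}\le\mu J^{2-2\alpha}\big(-c_0\,\E\|y\|^{30}+C_0\,\alpha\,\E\,Q_J^{30}\big).
\]
As $y(0)=0$, this yields $\sup_{t\le T}\E\|y\|^{30}\lesssim\alpha\sup_{t\le T}\E\,Q_J^{30}$ for every $T$.

Set $a_J=\sup_{t\le T}(\E\|\chi_Jv(t)\|^{30})^{1/30}$. By Minkowski's inequality,
\[
a_J\lesssim\alpha^{1/30}\sum_{J'}\Big(\frac{J'}J\wedge\frac J{J'}\Big)a_{J'}+N^{-1}\one_{\{J\le5N\}}.
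\]
For $J_*\ge1$, let $b_J=(J\wedge J_*)^{15/16}$ and $\mathsf S=\sup_Jb_Ja_J$. The moment bounds on $v$ show that $\mathsf S<\infty$. Moreover, uniformly in $J$ and $J_*$,
\[
\sum_{J'}\Big(\frac{J'}J\wedge\frac J{J'}\Big)\frac{b_J}{b_{J'}}\le\sum_{J'\le J}\Big(\frac{J'}J\Big)^{1/16}+\sum_{J'>J}\frac J{J'}\lesssim1.
\]
Thus $\mathsf S\lesssim\alpha^{1/30}\mathsf S+N^{-1/16}$. For small $\alpha_0$ we conclude that $\mathsf S\lesssim N^{-1/16}$. Letting $J_*\to\infty$ and $T\to\infty$ proves \eqref{eq:block}.
\end{proof}

\end{document}
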